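\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\newcommand{\df}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathcal C}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Conformastationary spacetimes with essential conformal group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to coverings, the smooth Lorentzian manifolds of dimension at least three that have a complete timelike conformal field and whose conformal group preserves no metric in the conformal class. The distinguishing ones are the Einstein static universe, the complement of a vertical line in it, and a family of homogeneous plane waves. The compact ones are quotients of the Einstein static universe. In particular, the Lorentzian Lichnerowicz conjecture holds for smooth conformastationary manifolds.
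\end{abstract}

\maketitle

\section{Introduction}
A Lorentzian manifold $(M,g)$ is \emph{conformastationary} if it has a complete timelike conformal vector field $K$. When it is distinguishing, it splits as $S\times\R$ with $K=\partial_t$ \cite{JS}, and its light rays are governed by a Randers metric on $S$, the Fermat metric. Javaloyes, Lichtenfelz and Piccione \cite{JLP} identified the conformal maps that preserve $K$, modulo the flow of $K$, with the almost isometries of the Fermat metric. All such maps are isometries once $g$ is normalized by $g(K,K)=-1$. The full conformal group is described in \cite{JLP} as a fibration over the orbit of $K$, which leaves open whether it too is a group of isometries in disguise.

A conformal group is called \emph{essential} when it preserves no metric in the conformal class. By the theorem of Ferrand and Obata \cite{Fer,Ob}, the round sphere and Euclidean space are the only Riemannian manifolds with essential conformal group. No such list exists for general Lorentzian manifolds: there are noncompact examples that are not conformally flat \cite{Al}, and compact ones of infinitely many topological types \cite{Fr05}. The Lorentzian Lichnerowicz conjecture \cite{DG} asserts that the compact examples are conformally flat. Known cases include essential actions of noncompact simple Lie groups \cite{Pe}, a locally homogeneous setting \cite{Me}, and, for real-analytic metrics, finite fundamental group \cite{MP} and the identity component in dimension three \cite{FM}; see also the local version in \cite{DFMPZ}. Without compactness, plane waves appear in the classification of the conformally homogeneous examples \cite{AG,LMZ}. Garc\'ia-Heveling and Zeghib \cite{GZ} conjectured that the Einstein static universe is the only causal example without observer horizons.

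The purpose of this paper is to obtain a list of Ferrand--Obata type for all conformastationary manifolds of dimension $n\ge3$. We prove in Theorem~\ref{main} that, if the conformal group is essential, then the universal covering is conformal to one of the following:
\begin{enumerate}[(a)]
\item the Einstein static universe $\E=\R\times S^{n-1}$;
\item the complement $\E^*$ of a vertical line in $\E$;
\item a \emph{self-similar wave of degree} $m\geq2$, that is, $\R^2\times\R^{n-2}$ with the metric
\begin{equation}\label{wave}
2\,\df u\,(\df v+A)+H\,\df u^2+|\df x|^2,
\end{equation}
where $A$ is a one-form on $\R^{n-2}$ whose coefficients are homogeneous polynomials of degree $m-1$, and $H\le0$ is a homogeneous polynomial of degree $2m-2$ (both may vanish).
\end{enumerate}
All these spaces do occur. If $M$ is distinguishing, then $M$ itself is in the list, and one can take $m=2$ in (c). If $M$ is compact, only (a) occurs, which gives the Lichnerowicz conjecture for these manifolds. The metric is only assumed smooth, and no condition is imposed on the group, whose essential part might a priori be discrete.

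The paper is organized as follows. In Section~\ref{s2} we introduce the cone of causal conformal fields. When its nonzero elements have no zeroes, the conformal factors satisfy a Harnack inequality (Lemma~\ref{harnack}). Moreover, after sliding a curve along $K$, the length of its image is controlled by the conformal factor alone, however large the boost part of the map may be (Lemma~\ref{slide}). This is the main tool. Letting the group act on its conformal fields is in the spirit of the work of Piccione and Zeghib on isometries \cite{PZ}.

In Section~\ref{s3} we show that bounded conformal factors yield a smooth invariant metric. The action need not be proper, so one cannot average. Instead we show that orbit closures are submanifolds, as in Molino's theory \cite{Mo}, and we work in their tubular neighborhoods.

In Section~\ref{s4} we show that unbounded conformal factors yield a fixed point with conformal factor different from one, and from it the metric \eqref{wave}. Section~\ref{s5} deals with causal conformal fields having a zero. The local flatness arguments in these two sections are of the kind used in \cite{Fr12,FM13}. Finally, Section~\ref{s6} contains the classification and its consequences.

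\section{Conformastationary manifolds and causal conformal fields}\label{s2}
Throughout, $(M,g)$ is a smooth connected conformastationary manifold of dimension $n\ge3$, time-oriented by $K$. No causality condition is assumed unless stated. Let $G$ be the Lie group of conformal diffeomorphisms that preserve the time orientation. Its Lie algebra $\g$ consists of the complete conformal fields, and $\Ad_f=f_*$. Recall that a conformal field, or a conformal immersion, on a connected open set is determined by its $2$-jet at one point.

We normalize $g$ by $g(K,K)=-1$. The flow $\phi^s$ of $K$ then preserves $g$ and the Riemannian metric
\[g_K=g+2g(K,\cdot)\otimes g(K,\cdot),\]
with which we measure norms and lengths. For $f\in G$ write $f^*g=\lambda_f^2g$, with $\lambda_f>0$. The singular values of $\df f_x$ are $\lambda\mu,\lambda,\dots,\lambda,\lambda/\mu$, where $\lambda=\lambda_f(x)$ and $\mu\geq1$. In particular $\|\Lambda^2\df f\|=\lambda_f\|\df f\|$. Let $W$ be the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$. Their conformal invariance and their skew symmetries give, with $c_n$ a dimensional constant,
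\begin{equation}\label{weyl}
|W_x|\le c_n\|\df f_x\|^2|W_{f(x)}|\quad(n\geq4),\qquad
|W_x|\le c_n\lambda_f(x)\|\df f_x\|^2|W_{f(x)}|\quad(n=3).
\end{equation}
Hence $M$ is conformally flat near any \emph{attracting} fixed point of an element of $G$, that is, one where all the eigenvalues of the differential have modulus less than one.

\begin{defi}
The conformal group is \emph{essential} if it preserves no smooth metric conformal to $g$. We say that $G$ has \emph{bounded distortion} if for every compact $Q\subset M$ the numbers $\lambda_f(x)$, with $f\in G$ and $x,f(x)\in Q$, are bounded above (and hence, taking inverses, bounded away from zero).
\end{defi}
An invariant metric in the conformal class is the same as an invariant positive volume density. As $G$ has index at most two in the conformal group, one of these groups is essential if and only if the other is.

\subsection{The models}\label{models}
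The space $\E$, with the metric $-\df t^2+g_{S^{n-1}}$, is the universal covering of the space of null rays in $\R^{2,n}$. By Liouville's theorem, the conformal fields on any connected open subset of $\E$ form the algebra $\mathfrak{so}(2,n)=\Lambda^2\R^{2,n}$. Let $\theta$ be the distance to the north pole and $o=(0,\text{north pole})$. The region $|t|+\theta<\pi$ is conformal to Minkowski space, with origin $o$. Its dilations extend to $\E$ and preserve $\E^*=\{\theta<\pi\}$. So $\E$ and $\E^*$ are conformastationary with essential conformal group.

On a self-similar wave, $\partial_u-\partial_v$ is a complete timelike Killing field, which we take to be future-pointing. The maps $(u,v,x)\mapsto(\lambda^{2-m}u,\lambda^mv,\lambda x)$ are homotheties fixing the origin, so the conformal group is essential. We denote by $\mathbb W_0$ the wave with $A=0$ and $H=-|x|^2$.

The following argument for the failure of causality conditions is well known; compare \cite{FS}.
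\begin{lemma}\label{wavelemma}
Self-similar waves are geodesically complete. If $m>2$ and $(\df A,H)\neq(0,0)$, the wave is not distinguishing. In $\mathbb W_0$, the origin chronologically precedes every point $(T,v,0)$ with $T>\pi$.
\end{lemma}
\begin{proof}
Along a geodesic, $\dot u$ and $|\dot x|^2-\dot u^2H(x)$ are constant. Hence $\dot x$ is bounded. Since $v$ is obtained by a quadrature, the geodesic is complete.

For $T>0$, the origin chronologically precedes $(T,v,0)$ if there is a loop $x:[0,T]\to\R^{n-2}$ based at $0$ with
\[\int_0^T\big(\tfrac12|\dot x|^2+A(\dot x)+\tfrac12H(x)\big)\df u<-v.\]
Multiplying the loop by $R$ multiplies the three terms by $R^2$, $R^m$ and $R^{2m-2}$. If $m>2$ and $(\df A,H)\ne(0,0)$, the integral is therefore unbounded below for every $T>0$. It follows that all the points $(0,v,0)$ have the same chronological future. In $\mathbb W_0$ with $T>\pi$, use multiples of $\sin(\pi u/T)$.
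\end{proof}

\subsection{The causal cone}
Let $\C\subset\g$ be the set of fields that are future-pointing causal or zero at every point. It is a closed convex $\Ad(G)$-invariant cone containing $K$, and it contains no line. Its span $V$ is an ideal of $\g$, on which we fix a norm. We say that $\C$ \emph{has no zeroes} if its nonzero elements vanish nowhere. The symbol $\asymp$ denotes equality up to bounded positive factors.

\begin{lemma}\label{harnack}
Assume that $\C$ has no zeroes and let $Q\subset M$ be compact. Then $|Y(x)|\asymp|Y|$ for $Y\in\C$ and $x\in Q$. Moreover, for $f\in G$ and $x,f(x)\in Q$,
\[\lambda_f(x)^2\asymp|\Ad_fK|\,/\,|\Ad_f^{-1}K|.\]
\end{lemma}
\begin{proof}
The first claim follows from the compactness of the unit sphere of $\C$. Since $K$ is timelike, $\lambda\mu=\|\df f_x\|\asymp|\df f_x(K)|\asymp|\Ad_fK|$. The same argument for $f^{-1}$ gives $\mu/\lambda\asymp|\Ad_f^{-1}K|$.
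\end{proof}
The point is that the right-hand side does not depend on $x$.

\begin{lemma}\label{slide}
Let $f\in G$ and let $c:[0,1]\to M$ be a piecewise smooth curve of length $\ell$. There is a function $s:[0,1]\to[-2\ell,2\ell]$, with $s(0)=0$ and depending continuously on $c$, such that the curve $c^f(t)=\phi^{s(t)}(c(t))$ satisfies
\begin{equation}\label{speed}
|(f\circ c^f)'(t)|\le3\lambda_f(c^f(t))\,|c'(t)|.
\end{equation}
Assume that $\C$ has no zeroes, and fix a compact set $Q$ and $\ell_0>0$. There are $\varepsilon,C>0$ with the following property. If $c$ and $f(c(0))$ lie in $Q$, $\ell\le\ell_0$ and $\ell\lambda_f(c(0))<\varepsilon$, then $\lambda_f\le C\lambda_f(c(0))$ along $c^f$, and $f\circ c^f$ has length at most $C\ell\lambda_f(c(0))$.
\end{lemma}
\begin{proof}
Put $Y=\Ad_f^{-1}K$. We require $c^f$ to be $g$-orthogonal to $Y$, that is,
\[s'=-g(\df\phi^s(c'),Y)\,/\,g(K,Y)\qquad\text{at the point }\phi^s(c).\]
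As $Y$ is timelike, $|Y|\le\sqrt2\,|g(K,Y)|$, and so $|s'|\le\sqrt2\,|c'|$. Since $K$ is complete, the solution is defined on $[0,1]$, and $|(c^f)'|\le3|c'|$. The curve $f\circ c^f$ is orthogonal to $K$, so its speed can be computed with $g$. This gives \eqref{speed}, because $g\le g_K$.

For the second part, $c^f$ stays in a compact set that depends only on $Q$ and $\ell_0$. As long as $f\circ c^f$ stays in a fixed compact neighborhood of $Q$, Lemma~\ref{harnack} bounds $\lambda_f$ along $c^f$ by a multiple of $\lambda_f(c(0))$. By \eqref{speed}, the curve cannot leave that neighborhood if $\varepsilon$ is small.
\end{proof}

\section{Bounded distortion and invariant metrics}\label{s3}
In this section we assume that $\C$ has no zeroes and that $G$ has bounded distortion. Let $\mathcal S=M\times\R$, where $(x,t)$ stands for the scalar product $e^{2t}g_x$. The group $G$ acts by $f\cdot(x,t)=(f(x),t-\log\lambda_f(x))$. This action commutes with the vertical translations $p\mapsto p+r$.

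We will use conformal normal coordinates, given by the exponential map of the normal Cartan connection \cite{CS}. Every $1$-jet $j$ at $x$ of a metric in the conformal class determines a map $\Exp_j$ from a neighborhood of $0$ in $T_xM$ to $M$, whose differential at $0$ is the identity. It depends smoothly on $j$, and $f\circ\Exp_j=\Exp_{f_*j}\circ\,\df f$. Pushing forward the volume that $j$ defines on $T_xM$, we lift it to a map $\widehat{\Exp}_j$ into $\mathcal S$, which is again smooth and equivariant.

Suppose that a smooth section of $\mathcal S$ is given over a nondegenerate submanifold of positive dimension. Then each point of the submanifold has a \emph{preferred $1$-jet}: the unique one that extends the section and makes the mean curvature vanish there.

We also need the following theorem \cite[Theorem B]{Wi}, whose $C^1$ version is due to \cite{RSS}. \emph{Let $R$ be a locally compact subset of a smooth manifold. If any two points of $R$ are related by a germ of a smooth ambient diffeomorphism carrying $R$ to $R$, then $R$ is a smooth submanifold.}

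\begin{lemma}\label{closure}
The closure $R$ of a $G$-orbit in $\mathcal S$ is a smooth section over a closed submanifold $N\subset M$, and every $G$-orbit in $N$ is dense in $N$.
\end{lemma}
\begin{proof}
Bounded distortion forces $\lambda_f(x)=1$ whenever $f(x)=x$. So the orbit of $p=(x,t)$ is a section over the orbit of $x$, which is nondegenerate because it is tangent to $K$. Let $j(p)$ be the preferred $1$-jet, and let $\nu_x=\g(x)^\perp$, a spacelike subspace. Both are equivariant. Both vary continuously as long as $\dim\g(x)$ stays constant, since they can be computed from the $1$-jets of the fields in a fixed complement of the isotropy algebra.

Suppose that $f_k\cdot p\to p'=(x',t')$. Apply Lemma~\ref{slide} to $f_k^{-1}$ and to short curves from $f_k(x)$ to $x'$. We obtain $s_k\to0$ with $f_k^{-1}\phi^{s_k}(x')\to x$. Thus each of $x,x'$ lies in the orbit closure of the other. By semicontinuity, $\dim\g(x')=\dim\g(x)$.

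Consequently $j(f_k\cdot p)\to j(p')$, and along a subsequence the maps $\df f_k|_{\nu_x}$ converge to an isomorphism $L:\nu_x\to\nu_{x'}$. For small $w\in\nu_x$ and $r\in\R$, put
\[q(w,r)=\widehat{\Exp}_{j(p)}(w)+r,\qquad q'(w,r)=\widehat{\Exp}_{j(p')}(Lw)+r.\]
By equivariance, $f_k\cdot q\to q'$ smoothly near $(0,0)$. Let $\mathfrak m,\mathfrak m'\subset\g$ be complements of the isotropy algebras of $x$ and $x'$. The maps
\[\Psi(Y,w,r)=\exp(Y)\cdot q(w,r),\qquad\Psi'(Y',w,r)=\exp(Y')\cdot q'(w,r),\]
with $Y\in\mathfrak m$ and $Y'\in\mathfrak m'$, are local parametrizations of $\mathcal S$ at $p$ and at $p'$. The maps $\exp(Y')f_k\cdot q(w,r)$ converge smoothly to $\Psi'$, so they take the value $p'$ at arguments tending to zero. Hence $p$ lies in the orbit closure of $p'$.

We have shown that lying in an orbit closure is a symmetric relation on $\mathcal S$. So every orbit in $R$ is dense in $R$. Take $p,p'\in R$ in the construction above. The points $q(w,r)$ and $q'(w,r)$ have the same orbit closure. Therefore, after identifying $\mathfrak m$ with $\mathfrak m'$, the germ $\Psi'\circ\Psi^{-1}$ carries $R$ to $R$. By the theorem quoted above, $R$ is a smooth submanifold.

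Bounded distortion makes the projection $R\to M$ proper. It is injective: if $p$ and $p+r$ lie in $R$, then $R+r=R$, and so $r=0$. The germs $\Psi'\circ\Psi^{-1}$ commute with vertical translations, so the vertical direction is tangent to $R$ everywhere or nowhere. The first option contradicts injectivity. Thus the projection is a closed embedding.
\end{proof}

\begin{prop}\label{invariant}
If $\C$ has no zeroes and $G$ has bounded distortion, then $G$ preserves a smooth metric conformal to $g$.
\end{prop}
\begin{proof}
It suffices to find, for each $x\in M$, a smooth invariant volume density $\rho\geq0$ with $\rho(x)>0$. Indeed, a countable sum of such densities with rapidly decreasing coefficients is then smooth, invariant and positive.

Let $R$ and $N$ be given by Lemma~\ref{closure} for the orbit of $(x,0)$. As $K$ is tangent to $N$, the normal bundle $\nu$ is spacelike. The section $R$ gives invariant metrics on $N$ and on the fibers of $\nu$, hence an invariant volume on $\nu$. Through the preferred $1$-jets it also gives an equivariant normal exponential map $E$. Let $\nu_\delta$ be the set of normal vectors of norm less than $\delta$.

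Choose a neighborhood $B$ of $x$ in $N$ and $\delta_0>0$ such that $E$ embeds $\nu_{\delta_0}|_B$ onto an open set $O$ with $O\cap N=B$. Since $G\cdot B=N$, the map $E$ is a local diffeomorphism on all of $\nu_{\delta_0}$.

We claim that $E$ is injective on $\nu_\delta$ for small $\delta$. Let $E(w)=E(w')$ with $w,w'\in\nu_\delta$. Orbits in $N$ being dense, we may assume that $w'=f\cdot w''$, and that $w$ and $w''$ are based at points $\delta$-close to $x$. The curve $c(t)=E((1-t)w'')$ has length $O(\delta)$. By Lemma~\ref{slide} and bounded distortion, $f\circ c^f$ has length $O(\delta)$. It starts at $E(w)$, so it stays in $O$.

This curve has two lifts through $E$. One lies in $\nu_{\delta_0}|_B$, and the other is $t\mapsto f\phi^{s(t)}\cdot((1-t)w'')$. At $t=1$ both equal the same zero vector. Hence they coincide, and at $t=0$ we get $w=w'$.

Next, $E(\overline{\nu_{\delta/2}})$ is closed in $M$. Indeed, let $z_k\to z$ with $z_k$ in this set. Choose $f_k\in G$ so that, along a subsequence, $f_k(z_k)$ converges to a point of the open set $E(\nu_\delta)$. Lemma~\ref{slide} gives $s_k\to0$ such that $f_k\phi^{s_k}(z)$ has the same limit. So $z\in E(\nu_\delta)$, and the claim follows by continuity of $E^{-1}$.

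Now multiply the volume of $\nu$ by a radial bump function supported in $\nu_{\delta/2}$, push it forward by $E$, and extend it by zero. This is the required $\rho$.
\end{proof}

\section{Unbounded distortion and self-similar waves}\label{s4}
In this section we assume that $\C$ has no zeroes and that $G$ does not have bounded distortion.

\begin{prop}\label{fixed}
The manifold $M$ is not compact, and there are $h\in G$ and $y\in M$ with $h(y)=y$ and $\lambda_h(y)<1$. For any such $h$ and $y$, an open set that contains $y$ and is invariant under $h$ and under the flow of $K$ is all of $M$.
\end{prop}
\begin{proof}
If $M$ were compact, Lemma~\ref{harnack} would make the values of each $\lambda_f$ comparable with one another, uniformly in $f$. As $\int\lambda_f^n=\operatorname{vol}(M)$, the distortion would be bounded.

Choose $f_k\in G$ and $x_k\to x$ with $f_k(x_k)\to y_0$ and $\lambda_{f_k}(x_k)\to0$. Let $B$ be a closed coordinate ball centered at $y_0$. Join $x_k$ to each $z\in B$ by a curve that depends continuously on $z$, has bounded length, and lies in a fixed compact set. Lemma~\ref{slide} gives continuous functions $s_k$ on $B$ such that, uniformly in $z$,
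\[f_k\phi^{s_k(z)}(z)\to y_0,\qquad\lambda_{f_k}\big(\phi^{s_k(z)}(z)\big)\to0.\]
For large $k$, Brouwer's theorem gives $y\in B$ with $f_k\phi^{s_k(y)}(y)=y$. Take $h=f_k\phi^{s_k(y)}$.

For the last claim, apply Lemma~\ref{slide} to $h^k$ and a curve from $y$ to any $z\in M$. It gives numbers $s_k$ with $h^k\phi^{s_k}(z)\to y$.
\end{proof}

Fix such $h$ and $y$. Put $\lambda=\lambda_h(y)$, let $\alpha$ be the spectral radius of $\df h_y$, and let $\beta=\lambda^2/\alpha$, which is the smallest modulus of an eigenvalue. By Lemma~\ref{harnack},
\begin{equation}\label{growth}
|\Ad_h^kY|\asymp|\df h_y^k(Y(y))|\qquad(Y\in\C,\ k\in\mathbb Z).
\end{equation}
Hence the eigenvalues of $\Ad_h$ on $V$ have modulus in $[\beta,\alpha]$.

\begin{lemma}\label{mink}
If $\alpha<1$, then $M$ is conformal to Minkowski space.
\end{lemma}
\begin{proof}
By \eqref{weyl}, $M$ is conformally flat near $y$, and there $h$ is a M\"obius transformation. As $1$ is not an eigenvalue of $\df h_y$, there is a Minkowski chart in which $h$ is a linear map $h_0$. The inverse $\iota$ of this chart extends, by $\iota=h^{-k}\iota h_0^k$, to a conformal embedding of Minkowski space into $M$.

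Conformal fields on Minkowski space are polynomial of degree at most two. On the quadratic parts, $\Ad_h$ acts with eigenvalues of modulus greater than one, whereas on $V$ they have modulus less than one. So $\iota^*K$ is affine, hence complete. The image of $\iota$ is thus invariant under $h$ and $\phi^s$, and it equals $M$ by Proposition~\ref{fixed}.
\end{proof}

From now on let $\alpha\geq1$. Then $\df h_y$ has two null eigenlines, with eigenvalues $\alpha$ and $\beta$. On their orthogonal complement it is $\lambda$ times an isometry. Write $\beta=\lambda^m$, where $m\geq2$ is for the moment a real number.

\begin{lemma}\label{PZ}
There are $P,Z\in\C$, spanning the two null eigenlines at $y$, such that $\Ad_hP=\alpha P$, $\Ad_hZ=\beta Z$ and $[Z,V]=0$.
\end{lemma}
\begin{proof}
By \eqref{growth}, the sequence $\alpha^{-k}\Ad_h^kK$, $k\geq0$, is bounded in $\C$. A limit point $P$ of its Ces\`aro means satisfies $\Ad_hP=\alpha P$. The vector $P(y)$ is the component of $K(y)$ along the $\alpha$-eigenline, which is nonzero. Using $h^{-1}$ we obtain $Z$.

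The operator $\operatorname{ad}Z$ multiplies the generalized eigenvalues of $\Ad_h$ by $\beta$. Since $\alpha\beta^2=\lambda^2\beta<\beta$, we have $(\operatorname{ad}Z)^2=0$ on $V$. For $Y\in\C$, the invariance of $\C$ under the flow of $Z$ gives $Y+t[Z,Y]\in\C$ for all $t\in\R$. As $\C$ is closed and contains no line, $[Z,Y]=0$.
\end{proof}

\begin{lemma}\label{normal}
There is a conformal immersion $\iota$ of a self-similar wave into $M$ with $\iota(0)=y$, $\iota_*\partial_u=P$, $\iota_*\partial_v=-Z$ and $h\iota=\iota h_0$. Here $h_0(u,v,x)=(\alpha u,\beta v,\lambda Ux)$, with $U$ orthogonal.
\end{lemma}
\begin{proof}
Near $y$, rescale the metric so that $g(P,Z)=-1$. The commuting fields $P$ and $Z$ become Killing fields, and $h^*g=\alpha\beta g=\lambda^2g$. Their orbits are Lorentzian surfaces, so the local orbit space is Riemannian. On it $h$ induces a homothety $\bar h$ of ratio $\lambda<1$ with a fixed point. Iterating $\bar h$ shows that the curvature vanishes, so $\bar h(x)=\lambda Ux$ in Euclidean coordinates.

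In coordinates with $P=\partial_u$ and $Z=-\partial_v$ we have
\[g=2\omega_1\omega_2+H\omega_1^2+H'\omega_2^2+|\df x|^2,\qquad\omega_1=\df u+A',\quad\omega_2=\df v+A,\]
where the functions $H,H'$ and the one-forms $A,A'$ depend only on $x$. Since $h^*\omega_1=\alpha\omega_1$ and $h^*\omega_2=\beta\omega_2$,
\[\bar h^*H=\lambda^{2m-2}H,\quad\bar h^*H'=\lambda^{2-2m}H',\quad\bar h^*\df A=\lambda^m\df A,\quad\bar h^*\df A'=\lambda^{2-m}\df A'.\]

Suppose that a smooth covariant tensor $T$ of order $p$ satisfies $\bar h^*T=\lambda^aT$. Comparing norms, its Taylor terms of degree different from $a-p$ vanish. The remainder, which is flat at $0$, vanishes by iteration of $\bar h$. So the coefficients of $T$ are homogeneous polynomials of degree $a-p$.

Thus $H'=0$ and $\df A'=0$, while $H$ and $\df A$ are polynomial, of degrees $2m-2$ and $m-2$. Also $H\le0$, because $P$ is causal. In particular $m$ is an integer, unless $H$ and $\df A$ vanish; in that case we will get Minkowski space, which is a wave of degree two.

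Adding functions of $x$ to $u$ and $v$, we arrange that $A'=0$ and that $A$ is the radial primitive of $\df A$. Then $g$ is \eqref{wave} and $\bar h^*A=\beta A$, whence $h=h_0$. Extend the parametrization to all values of $(u,v)$ by the flows of $P$ and $Z$, and then to all values of $x$ by $\iota=h^{-k}\iota h_0^k$.
\end{proof}

\begin{prop}\label{wavecase}
The manifold $M$ is conformally covered by a self-similar wave. If $M$ is distinguishing, it is conformal to a self-similar wave of degree two.
\end{prop}
\begin{proof}
By Lemma~\ref{mink}, we may assume that no element of $G$ has an attracting fixed point. In particular $\alpha\ge1$. We pull back the elements of $V$ by $\iota$ and work on the wave, whose metric we call $g_0$.

Let $Y\in V$, with $\mathcal L_Yg_0=\varphi g_0$. As $Y$ commutes with $\partial_v$ and $\df u=g_0(\partial_v,\cdot)$, we get $\mathcal L_Y\df u=\varphi\,\df u$. Hence
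\[Y=\kappa(u)\partial_u+\xi(u,x)\cdot\partial_x+\eta(u,x)\partial_v,\qquad\varphi=\kappa'(u).\]
Each $\xi(u,\cdot)$ is a homothetic field of Euclidean space, and so it is affine.

We claim that $\kappa$ is constant. The space of functions $\kappa$ obtained from $V$ contains the constants and is invariant under translations, thanks to $P$ and its flow. If the claim failed, some $Y\in V$ would have $\kappa(0)=0$ and $\kappa'(0)=-1$. Its flow $\psi^t$ is complete on the hyperplane $u=0$. There it commutes with $\partial_v$ and induces similarities of ratio $e^{-t/2}$ in $x$. For $t>0$, the map $h_0\psi^t$ therefore has a fixed point in this hyperplane. The eigenvalues at that point have moduli $\beta$, $\lambda e^{-t/2}$ and $\alpha e^{-t}$. For large $t$ we obtain an element of $G$ with an attracting fixed point, a contradiction.

It follows that $\iota^*K$ is complete: along its integral curves $u$ is affine, $x$ solves a linear equation, and $v$ is given by a quadrature. By Proposition~\ref{fixed}, $\iota$ is onto. Hence $g(P,Z)$ vanishes nowhere, and $\iota$ is a local isometry for the normalization $g(P,Z)=-1$. A local isometry from a geodesically complete manifold to a connected one is a covering \cite[Corollary 7.29]{ON}, so Lemma~\ref{wavelemma} proves the first assertion.

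Let $M$ be distinguishing, and suppose that $\iota(u_0,v_0,x_0)=y$. Applying $h^k$ and then the flow of $P$, we get
\[\exp(-\alpha^ku_0P)(y)=\iota(0,\beta^kv_0,\lambda^kU^kx_0)\longrightarrow y.\]
If $u_0\neq0$, a nonconstant causal curve starting at $y$ returns arbitrarily close to $y$. Then its points near $y$ have the same future as $y$, or the same past, which is excluded. So $u_0=0$, and local injectivity at the origin gives $v_0=0$ and $x_0=0$. Thus $\iota$ is a diffeomorphism. By Lemma~\ref{wavelemma}, either $m=2$ or the wave is Minkowski space.
\end{proof}

\section{Causal conformal fields with zeroes}\label{s5}
In this section we assume that some nonzero $Y\in\C$ vanishes at a point $y$. Write $\langle\cdot,\cdot\rangle=g_y$ and use normal coordinates at $y$. The linear part of $Y$ takes values in the closed future cone, so it vanishes. Hence the $2$-jet of $Y$ is
\begin{equation}\label{special}
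2\langle w,x\rangle x-\langle x,x\rangle w
\end{equation}
for some $w\neq0$. This vector has squared norm $\langle x,x\rangle^2\langle w,w\rangle$, so $w$ is causal.

For any vector field $e$ that is timelike at $y$, the bracket $[e,Y]$ vanishes at $y$. Its linear part is a nonzero multiple of
\[D_e(x)=-x-\frac{\langle w,x\rangle e-\langle e,x\rangle w}{\langle w,e\rangle}.\]
If $w$ is parallel to $e$, then $D_e=-\mathrm{Id}$. Otherwise $D_e$ equals $-\mathrm{Id}$ on $\{e,w\}^\perp$, and the two null lines of $\operatorname{span}(e,w)$ are eigenlines, with eigenvalues $-1\pm\tau$. Here
\[\tau^2=1-\langle e,e\rangle\langle w,w\rangle/\langle w,e\rangle^2\in(0,1].\]
Let $D\in\g$ be the multiple of $[K,Y]$ with linear part $D_K$. Its time-one map $h$ fixes $y$, and $\lambda_h(y)=e^{-1}$.

\begin{lemma}\label{flat}
$M$ is conformally flat near $y$.
\end{lemma}
\begin{proof}
If $w$ is timelike, $y$ is an attracting fixed point of $h$. So let $w$ be null. Then $D_e(w)=0$, and the other null line $\ell_e$ of $\operatorname{span}(e,w)$ has eigenvalue $-2$.

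We first show that $W_y=0$ if $n\geq4$. Regard $W$ as a $(1,3)$-tensor, so that $\mathcal L_YW=0$. Since the $1$-jet of $Y$ vanishes at $y$, we have $\mathcal L_{[e,Y]}W=-\mathcal L_Y\mathcal L_eW=0$ at $y$. Thus $W_y$ is invariant under every $D_e$.

For a null vector $v$, let $\Phi(v)$ be the trace of the square of the symmetric operator $W_y(\cdot,v)v$ on the Euclidean space $v^\perp/\R v$. The function $\Phi$ is homogeneous of degree four and invariant under $\exp(tD_e)$, so it vanishes on $\ell_e$. Every null line other than $\R w$ is some $\ell_e$, and hence $\Phi=0$. The Weyl tensors with $\Phi=0$ form a proper $O(1,n-1)$-invariant subspace of an irreducible module. Therefore $W_y=0$.

The stable manifold of $h$ at $y$ is a hypersurface tangent to $\ell_K^\perp$, so it is transverse to $K$. At each of its points $z$, both $\lambda_{h^k}(z)$ and the distance from $h^k(z)$ to $y$ decay exponentially, while $\|\df h^k_z\|$ grows subexponentially. By \eqref{weyl}, $W_z=0$ in all dimensions. The flow of $K$ spreads this to a neighborhood of $y$.
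\end{proof}

\begin{prop}\label{zerocase}
$M$ is conformally covered by $\E$, $\E^*$ or $\mathbb W_0$. If $M$ is causal, the covering is a diffeomorphism. If $M$ is compact, the covering space is $\E$.
\end{prop}
\begin{proof}
Choose a conformal embedding $\sigma$ of a ball $B\subset\E$ around $o$, with $\sigma(o)=y$. It identifies $\g$ with a subalgebra of $\mathfrak{so}(2,n)$. Every conformal extension of $\sigma$ to a connected open set intertwines the two actions of $\g$. If $o$ lies over the ray of $\xi\in\R^{2,n}$, the field with $2$-jet \eqref{special} is a multiple of $\xi\wedge w$, where $w\in\xi^\perp/\R\xi$.

Let $\mathfrak w$ be the space of those $w$ for which $\xi\wedge w\in\g$. It is invariant under $D_K$. If our vector $w$ is timelike and not parallel to $K(y)$, it has nonzero components along two null eigenlines of $D_K$ with different eigenvalues, and so $\mathfrak w$ contains a null vector. Hence there are two cases.

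\smallskip
\emph{Case 1: $w$ is parallel to $K(y)$.} Then $D_K=-\mathrm{Id}$, so $-D$ is the Euler field of a suitable Minkowski chart. The algebra $\g$ is graded by $D$, and therefore contains the constant part of $K$. This translation, $D$ and $Y$ span a copy of $\mathfrak{so}(2,1)$. After a conformal transformation of $\E$, we may assume that this copy contains $\partial_t$ and that $-D$ generates the dilations of Subsection~\ref{models}.

The flow of $D$ extends $\sigma$ to the region $|t|+\theta<\pi$. Starting from the slice $t=0$, the flow of $\partial_t$ then gives a conformal immersion $\sigma:\E^*\to M$.

Replace $K$ by its average under the periodic flow $\Ad(\exp s\partial_t)$. It is still a timelike element of $\g$, and now $K=a\partial_t+\rho$, with $\rho$ a Killing field of $S^{n-1}$. The maximum of $|\rho|$ is attained along a great circle. As $K$ is timelike on $\E^*$, it is timelike on all of $\E$. So $g_K$ is a complete metric on $\E$, and $\sigma$ is a local isometry for $g_K$.

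If all smooth paths in $M$ lift through $\sigma$, then $\sigma$ is a covering. Otherwise some lift converges to a point $p$ of the line $\E\setminus\E^*$, while its image converges in $M$. This line has codimension at least two, and $\df\sigma$ is parallel. Hence $\sigma$ and $\df\sigma$ are Lipschitz near $p$, and $\sigma$ extends as a $C^1$ local isometry. The extension is smooth, and it is conformal for the Lorentzian metrics by continuity. The flow of $\partial_t$ extends $\sigma$ across the whole line. Then $\sigma:\E\to M$ is a covering, by completeness.

If $M$ is compact, $g_K$ is complete on every covering of $M$, which excludes $\E^*$.

\smallskip
\emph{Case 2: $\mathfrak w$ contains a null vector.} Call it $w$, and now let $Y=\xi\wedge w$. The plane $\Pi=\operatorname{span}(\xi,w)$ is totally isotropic, and $\langle K\xi,w\rangle\neq0$ because $K(y)$ is timelike. So for small $s\neq0$ the planes $\Pi$ and $e^{sK}\Pi$ are in duality. It follows that $Y$ and $\Ad(\exp sK)Y$ generate a subalgebra $\mathfrak s\cong\mathfrak{sl}(2,\R)$ of $\g$, with the following description. The space $\R^{2,n}$ consists of the pairs $(X,\eta)$, where $X$ is a $2\times2$ matrix and $\eta\in\R^{n-2}$. The quadratic form is $-\det X+|\eta|^2$, and $\mathfrak s$ acts by left multiplication on $X$. The simply connected group $\widetilde{SL}(2,\R)$ acts on $\E$ and on $M$.

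Let $\Sigma\subset\E$ be the surface $\eta=0$, which contains $o$. Its $\widetilde{SL}(2,\R)$-orbits are null geodesics, parametrized by the kernel of $X$ in $\R P^1$. Its complement is equivariantly diffeomorphic to $\widetilde{SL}(2,\R)\times S^{n-3}$. We may assume that $B$ contains a slice $\{\mathrm{pt}\}\times S^{n-3}$ meeting every component of $B\setminus\Sigma$. Extending $\sigma$ equivariantly from this slice, we obtain a conformal immersion of $\E\setminus\Sigma$ that agrees with $\sigma$ on $B\setminus\Sigma$.

Let $J\in\mathfrak s$ generate the rotations, and replace $K$ by its average under $\Ad(\exp sJ)$. Then $K$ commutes with $J$, so
\[K=aJ+K'+\rho,\]
where $K'$ is right multiplication by a traceless matrix and $\rho\in\mathfrak{so}(n-2)$. On $\Sigma$ the field $\rho$ vanishes, and $J$ and $K'$ are tangent to the two null foliations. Now $K$ is timelike at $o$ and off $\Sigma$, hence causal on $\Sigma$. So $K'$ induces on $\R P^1$ a nonzero projective field that does not change sign. Such a field has at most one zero.

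The points of $\Sigma$ near which $\sigma$ extends form a set that contains $o$ and is invariant under $\widetilde{SL}(2,\R)$ and the flow of $K$. Suppose first that $K'$ has no zero on $\R P^1$. Then $\sigma$ extends to $\E$, where $K$ is timelike. The metric $g_K$ is invariant under the cocompact flow of $J$, hence complete. So $\sigma:\E\to M$ is a covering.

Suppose now that $K'$ has a zero. Then $\sigma$ extends to the complement of one null geodesic, which we may take to be the locus where the first column of $X$ vanishes. Parametrize this complement by
\[X=\big(\epsilon,\ 2v\epsilon+|x|^2\epsilon^\perp\big),\quad\eta=x,\qquad\epsilon=(\cos u,\sin u),\quad\epsilon^\perp=(-\sin u,\cos u).\]
The induced metric is $2\,\df u\,\df v-|x|^2\df u^2+|\df x|^2$, so the complement is $\mathbb W_0$. In these coordinates $J=\partial_u$ and $K'=-b\,\partial_v$, with $b\neq0$.

The function $|x|$ is invariant under $K$, so its $g_K$-gradient has norm equal to the Lorentzian length of $K$ in $\mathbb W_0$. This is $O(1+|x|)$. Hence $|x|$ is bounded on curves of finite $g_K$-length. The translations in $(u,v)$ preserve $g_K$ and act cocompactly on $\{|x|\le r\}$. Thus $g_K$ is complete, and $\sigma:\mathbb W_0\to M$ is a covering.

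In this last situation the function $g(J,J)/g(J,K-aJ)=|x|^2/b$ descends to $M$, so $M$ is not compact. Moreover, a deck transformation preserves the plane $x=0$, and it acts there by a translation $(u_0,v_0)$, because it preserves $J$ and $K$. If it is nontrivial and $u_0=0$, then $M$ has a closed null curve. If $u_0\neq0$, Lemma~\ref{wavelemma}, applied to a power of it, gives a closed timelike curve.

\smallskip
It remains to treat causal $M$ covered by $\E$ or $\E^*$. The fiber of $\sigma$ over $y$ consists of zeroes of $Y$. In Case 1 these are the points over the rays of $\pm\xi$, which are $(2k\pi,\text{north pole})$ and $((2k+1)\pi,\text{south pole})$. In Case 2 they form the null geodesic over $\Pi$. In either case, any two zeroes in the covering space are joined in it by a causal curve. So the fiber is a single point.
\end{proof}

\section{Essential conformal groups of conformastationary spacetimes}\label{s6}
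We can now put the three cases together.

\begin{thm}\label{main}
Let $(M,g)$ be a smooth connected Lorentzian manifold of dimension $n\geq3$ with a complete timelike conformal vector field. If its conformal group is essential, then its universal covering is conformal to $\E$, to $\E^*$, or to a self-similar wave \eqref{wave}. Moreover:
\begin{enumerate}[(i)]
\item if $M$ is distinguishing, then $M$ itself is conformal to $\E$, to $\E^*$, or to a self-similar wave of degree two;
\item if $M$ is compact, then it is conformal to a quotient of $\E$.
\end{enumerate}
Conversely, $\E$, $\E^*$ and all self-similar waves are conformastationary and have essential conformal group.
\end{thm}
\begin{proof}
If a nonzero element of $\C$ has a zero, apply Proposition~\ref{zerocase}, recalling that distinguishing spacetimes are causal. Otherwise, Proposition~\ref{invariant} shows that $G$ does not have bounded distortion, and Propositions~\ref{fixed} and \ref{wavecase} apply. The converse was checked in Subsection~\ref{models}.
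\end{proof}

\begin{cor}
A smooth compact Lorentzian manifold of dimension at least three with a timelike conformal field and an essential conformal group is conformally flat.
\end{cor}

The proof also shows that the obvious obstruction to an invariant metric is the only one.
\begin{cor}
The conformal group of a conformastationary manifold of dimension at least three is essential if and only if some conformal diffeomorphism has a fixed point where its conformal factor is different from one.
\end{cor}
\begin{proof}
Such a map preserves no metric in the conformal class. Conversely, if the group is essential, such a map was found in Proposition~\ref{fixed} or before Lemma~\ref{flat}.
\end{proof}

Let us return to the spacetimes studied in \cite{JLP}.
\begin{cor}
Let $M=S\times\R$ be a distinguishing conformastationary spacetime of dimension at least three, not conformal to any of the spaces in Theorem~\ref{main}(i). Then its conformal class contains a stationary metric for which every conformal diffeomorphism is an isometry and every complete conformal field is Killing. If $S$ is compact, the only exception is the Einstein static universe.
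\end{cor}
\begin{proof}
The first assertion restates Theorem~\ref{main}(i). For the second, $\E^*$ and the waves are contractible, whereas $S\times\R$ is not when $S$ is closed.
\end{proof}

\begin{rem}
The waves of degree two are homogeneous plane waves: a rotation of $x$ depending on $u$ removes $A$. Plane waves are strongly causal \cite{FS}, so the list in Theorem~\ref{main}(i) is exact. It contains Minkowski space and $\mathbb W_0$, which are conformally flat. For $n\ge4$ it also contains spaces that are not, such as the one with $A=0$ and $H=-x_1^2$. We have not enumerated the non-distinguishing quotients of the models whose conformal group remains essential. The method makes no claim about the Lichnerowicz conjecture in the absence of a timelike conformal field.
\end{rem}

\end{document}
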